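\documentclass[10pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbf{P}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\Mb{\overline{M}}
\def\Kt{\widetilde{K}}
\def\Jd{\widehat{J}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\NN}{N}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
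\DeclareMathOperator{\rank}{rank}

\title{Symplectic bundles on K3 surfaces and O'Grady's sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct every projective hyperk\"ahler manifold of OG6 type from a moduli space of vector bundles on a K3 surface. The surface carries a symplectic action of $(\ZZ/2)^3$, and the bundles are equivariant and symplectic of rank four. The universal cover of their moduli space has degree sixteen, and the sixfold compactifies it with a boundary of codimension at least two. This gives locally complete families of OG6 type for all polarizations. For polarizations of square two, the K3 surfaces are explicit quartics.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Most projective hyperk\"ahler manifolds are known only through their periods. A polarized one moves in a family of dimension $b_2-3$, whose members are classified by the Torelli theorem, but this does not tell us how to build them. The examples that define the known deformation types are special: they contain exceptional divisors, which disappear in a general deformation. Constructing \emph{locally complete} families is therefore a basic problem. The hope for new constructions of polarized hyperk\"ahler manifolds was one of the motivations of Benedetti, Filippini, Manivel and Tanturri in their study of orbital degeneracy loci \cite{BFMT}.

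For the $K3^{[n]}$ type there are celebrated solutions, such as those of Beauville--Donagi, O'Grady and Debarre--Voisin \cite{BD,OG06,DV}, as well as infinite series coming from K3 categories \cite{BLMNPS}. For the Kummer type, constructions were found very recently by Floccari--Fu in dimension six \cite{FF} and by Giovenzana--Rojas--Song in dimension four \cite{GRS}. As far as we know, none was available for either of O'Grady's exceptional types. His sixfolds \cite{OG03,LS,PR} resolve moduli spaces of sheaves on abelian surfaces. They have Picard number at least three, and depend on three parameters instead of five. Mongardi, Rapagnetta and Sacc\`a realized them as birational quotients of manifolds of $K3^{[3]}$ type \cite{MRS}, and this description extends to the deformations in which the exceptional divisor survives (see \cite{FF}). Such deformations fill only hypersurfaces in the moduli spaces, and never have Picard number one.

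In this paper we solve the problem for the OG6 type, for all polarizations at once. We start from a projective K3 surface $S$ with a symplectic action of $\Gamma=(\ZZ/2)^3$. We consider the stable equivariant symplectic bundles of rank four on $S$ with $c_2=16$, such that every involution in $\Gamma$ has trace zero on the fibers over its fixed points. Theorem \ref{main} says that their moduli space is a smooth connected sixfold with fundamental group $(\ZZ/2)^4$. Its universal cover is the complement of a subset of codimension at least two in a manifold $X$ of OG6 type, and there is a Hodge isometry
\[
\HH^2(X,\ZZ)(2)\simeq \HH^2(S,\ZZ)^\Gamma .
\]
Moreover, \emph{every} projective manifold of OG6 type arises in this way.

The link with O'Grady's construction appears when $S$ is a Kummer surface. Our bundles then live on an abelian surface, and the Fourier--Mukai transform turns them into orthogonal bundles of rank four. By the exceptional isomorphism $\mathfrak{so}_4\simeq\mathfrak{sl}_2\times\mathfrak{sl}_2$, these come from bundles of rank two on an \'etale double cover, which are exactly those studied by O'Grady. The classes of his exceptional divisors correspond to classes of curves on $S$, so they can be deformed away by moving $S$.

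We use several ideas from earlier work. Fixed loci of dualities on moduli spaces of sheaves were used to produce singular symplectic varieties by Markushevich--Tikhomirov \cite{MT} and Arbarello--Sacc\`a--Ferretti \cite{ASF}. Floccari and Fu recover sixfolds of Kummer type from their quotients by automorphisms acting trivially on $\HH^2$ \cite{FF}, and our moduli space is an open subset of a quotient of the same nature. Deforming the surface and its polarization in turn is the method of O'Grady and Yoshioka \cite{OG97,Yo}. Like those of \cite{BLMNPS,FF}, our construction is modular, and it does not provide equations for $X$.

\medskip
In Section \ref{sec:bundles} we define the moduli space, state the theorem, and compactify the moduli space inside the fixed locus of an involution. In Section \ref{sec:def} we show that all these compactifications are locally trivial deformations of one another. Section \ref{sec:kummer} identifies one of them. In Section \ref{sec:families} we complete the proof and write down an explicit family. Two parameter counts are carried out in Appendix \ref{app}. We work over $\CC$.

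\section{Equivariant symplectic bundles}\label{sec:bundles}

In this section we introduce the moduli space $P(S,h)$. Using the McKay correspondence, we embed it in a hyperk\"ahler manifold of dimension fourteen, and deduce that it has a compactification with symplectic singularities.

\subsection{General setting}

Let $\Gamma=(\ZZ/2)^3$. A \emph{$\Gamma$-surface} is a projective K3 surface $S$ with a faithful symplectic action of $\Gamma$. Each of the seven involutions has eight fixed points. The stabilizer of a point embeds in $SL_2$, so it has order at most two. Hence there are fourteen orbits of length four, and all other orbits are free.

By \cite{Ni} (see also \cite{GS}), the action of $\Gamma$ on the lattice $\Lambda=\HH^2(S,\ZZ)$ does not depend on $S$, up to isometry. The invariant lattice $L=\Lambda^\Gamma$ has signature $(3,5)$, its discriminant group has order $2^{10}$, and $L^\perp$ contains no vector of square $-2$.

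We fix a large integer $N_0$. It only has to exceed finitely many absolute bounds that will appear below. A real class $h\in\NS(S)^\Gamma\otimes\RR$ of positive square is \emph{generic} if there is no $\xi\in\NS(S)^\Gamma$ with $\xi\cdot h=0$ and $-N_0\le\xi^2<0$. This excludes a locally finite set of hyperplanes, and is automatic when $\NS(S)^\Gamma$ has rank one.

Let $h$ be a generic invariant ample class. An equivariant bundle is called \emph{stable} if its non-zero invariant subsheaves of smaller rank have smaller slope. Its \emph{traces} are the fourteen traces of the involutions on its fibers, one for each orbit of length four.

\begin{definition}
We denote by $P(S,h)$ the moduli space of stable equivariant bundles $E$ on $S$ that admit an invariant symplectic form and satisfy
\begin{equation}\label{inv}
\rank E=4,\qquad c_1(E)=0,\qquad c_2(E)=16,\qquad\text{all traces of $E$ vanish}.
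\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $S$ be a $\Gamma$-surface and $h$ a generic invariant ample class.
\begin{enumerate}
\item The space $P(S,h)$ is a smooth connected sixfold with fundamental group $(\ZZ/2)^4$. Its universal cover is the complement of a closed subset of codimension at least two in a projective hyperk\"ahler manifold $X(S,h)$ of OG6 type.
\item There is a Hodge isometry $\HH^2(S,\ZZ)^\Gamma\simeq\HH^2(X(S,h),\ZZ)(2)$ which sends $h$ to an ample class.
\item Every projective hyperk\"ahler manifold of OG6 type is isomorphic to $X(S,h)$ for some such pair $(S,h)$.
\end{enumerate}
\end{theorem}

Here $(2)$ means that the Beauville--Bogomolov form $q$ is multiplied by two.

\subsection{Self-dual bundles}

Let $E$ be a stable equivariant bundle of rank $r$, with $c_1=0$ and $c_2=c$, and let $s$ be the sum of the squares of its traces. The moduli space of stable equivariant bundles is smooth at $E$, of dimension $e(E)=\dim\HH^1(E\otimes E^*)^\Gamma$.

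Suppose that $E$ is \emph{self-dual}, that is, equivariantly isomorphic to $E^*$. Then it carries an invariant bilinear form, unique up to scalar, which is symplectic or orthogonal. The self-dual bundles are the fixed points of an involution, so they form a smooth subvariety. Its dimension at $E$ is $d^+(E)=\dim\HH^1(\Sym^2E)^\Gamma$ in the symplectic case, and $d^-(E)=\dim\HH^1(\wedge^2E)^\Gamma$ in the orthogonal case. All these dimensions are even, since Serre duality endows the spaces with symplectic forms.

In the holomorphic Lefschetz formula, each of the $56$ fixed points contributes a quarter of the trace on the fiber. This gives
\begin{equation}\label{dimS}
e(E)=2+\frac{2rc-2r^2-s}{8},\qquad d^\pm(E)=\frac{(r\pm2)c-r^2\mp8r-s/2}{8}.
\end{equation}

\begin{lemma}\label{parity}
A self-dual stable bundle satisfying \eqref{inv} is symplectic. The space $P(S,h)$ is empty or smooth of pure dimension six.
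\end{lemma}

\begin{proof}
The invariant part of $\chi(E)$ is $(8-16)/8=-1$, so by stability $\HH^1(E)^\Gamma$ is a line. An invariant orthogonal form on $E$ would induce a symplectic form on this line, which is absurd. The dimension is given by \eqref{dimS}.
\end{proof}

\subsection{An ambient moduli space}\label{ambient}

Let $Y$ be the minimal resolution of $S/\Gamma$. It is a K3 surface with fourteen exceptional curves $C_i$. Let $p:\widetilde S\to S$ be the blow-up of the $56$ fixed points, and $p':\widetilde S\to Y$ the quotient map. The functor
\[
\Phi=Rp_*p'^*:D^b(Y)\longrightarrow D^b_\Gamma(S)
\]
is an equivalence \cite{BKR}. We identify $L_\QQ$ with the orthogonal of the $C_i$ in $\HH^2(Y,\QQ)$, which divides the form by eight. Then $h$ is nef and big on $Y$.

The functor $\Phi$ sends $\cO_Y$ to $\cO_S$, and a general point $y$ to a free orbit. It sends $\cO_{C_i}(-1)$ to a sheaf of length four on the $i$-th short orbit, on which the stabilizer acts by $-1$. The trace on the derived fiber of this sheaf is $-4$. Hence \eqref{inv} corresponds to the primitive Mukai vector
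\begin{equation}\label{vector}
v=4v(\cO_Y)+\sum_iv(\cO_{C_i}(-1))-9v(\cO_y)=\Big(4,\sum_iC_i,-5\Big),\qquad v^2=12.
\end{equation}

The walls for $v$ in the ample cone of $Y$ are defined by classes of bounded square. As $h$ is generic, those which contain $h$ are defined by combinations of the $C_i$. Choose a polarization $h-\sum\epsilon_iC_i$, with small general $\epsilon_i>0$, and let $M$ be the moduli space of Gieseker stable sheaves on $Y$ with Mukai vector $v$. It is a projective hyperk\"ahler manifold of dimension $14$, and $\HH^2(M,\ZZ)$ is Hodge isometric to $v^\perp$ \cite{OG97,Yo}. There is a universal sheaf $\mathbb E$, since $\chi=-1$. Donaldson's map
\[
\mu:L_\QQ\longrightarrow\HH^2(M,\QQ),\qquad x\longmapsto-\ch_2(\mathbb E)/x,
\]
is thus an embedding of Hodge structures. The orthogonal of its image is negative definite and of type $(1,1)$.

Let $\cA\subset D^b_\Gamma(S)$ be the category of complexes whose $\mathcal H^0$ is zero or torsion free and slope semistable of slope zero, whose $\mathcal H^1$ has finite length, and which have no other cohomology. Then $\cA[1]$ is the category of semistable objects of phase one for the stability condition induced by Bridgeland's $\sigma_{th,0}$, for $t\gg0$ \cite{Br,BO}. So $\cA$ is abelian of finite length. Its simple objects are the stable bundles of slope zero and the objects $T[-1]$, with $T$ an irreducible equivariant sheaf of finite length (see \cite[Section 2]{Hu08}; the equivariant case is identical). In particular $R\mathcal Hom(-,\cO_S)$ preserves $\cA$. The objects of $\cA$ of class $\Phi(v)$ have a proper good moduli space $\mathfrak M$, whose points are their S-equivalence classes \cite{AHLH,BO}.

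A sheaf $\cE\in M$ is slope semistable with respect to $h$, so $\Phi(\cE)\in\cA$. We get a morphism $M\to\mathfrak M$. By the positivity lemma of Bayer and Macr\`i \cite{BM1}, the class $\mu(h)$ is nef, and a curve has degree zero for $\mu(h)$ exactly when it is contracted in $\mathfrak M$. This class has positive square, so it is big and semiample. It defines a birational contraction
\[
\rho:M\longrightarrow\Mb,
\]
and $\Mb$ is finite over $\mathfrak M$. Since $\rho$ is crepant, it is an isomorphism exactly over the smooth locus $\Mb_{\rm reg}$.

\begin{lemma}\label{curves}
A curve is contracted by $\rho$ if and only if it is orthogonal to $\mu(L)$. Hence $\mu$ takes values in $\HH^2(\Mb,\QQ)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 12.2]{BM2}, the face of the Mori cone contracted by $\rho$ is spanned by the projections to $v^\perp$ of integral algebraic Mukai vectors $a$ with $a^2\ge-2$ and $|a\cdot v|\le6$. These projections have square at least $-5$. The component of $a$ in $L_\QQ$ is therefore an algebraic class orthogonal to $h$, with bounded square and bounded denominator. It vanishes because $h$ is generic. The last claim follows since $\Mb$ has rational singularities.
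\end{proof}

Let $M^s\subset M$ be the open set where $\Phi(\cE)$ is simple in $\cA$. It is the moduli space of all stable equivariant bundles $E$ satisfying \eqref{inv}. Indeed, near a fixed point $E$ is a sum of copies of $\cO$ and of its twist by the sign character. These are the images of line bundles of degrees $0$ and $-1$ on $C_i$. So $\Phi^{-1}(E)$ is a bundle, which is slope stable for $h$ and thus belongs to $M$. The set $M^s$ embeds as an open subset in $\mathfrak M$ and in $\Mb_{\rm reg}$.

The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{count}
The set $\Mb\setminus M^s$ has dimension at most $11$. The points of $\Mb_{\rm reg}\setminus M^s$ whose S-equivalence class is self-dual form a set of dimension at most $4$.
\end{lemma}

\subsection{The fixed locus of the duality}

By Lemma \ref{count}, $M^s$ is not empty. Its complement in $M$ contains no divisor, because $\rho$ is semismall \cite[Lemma 2.11]{Ka}. The variety $\Mb$ is the normalization of the closure of $M^s$ in $\mathfrak M$, so the duality induces an involution $\iota$ of $\Mb$.

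Over $M^s$, the class $\mu(x)$ is a fixed multiple of $\ch_2(\Phi(\mathbb E))/x$. This class does not change if we dualize $\Phi(\mathbb E)$, or twist it by a line bundle on $M^s$. Therefore $\iota$ fixes $\mu(L)$ pointwise. In particular it preserves the symplectic form.

By Lemma \ref{parity}, the fixed locus of $\iota$ in $M^s$ is $P=P(S,h)$. We denote by $F=F(S,h)$ the normalization of the closure of $P$ in $\Mb$, and again by $\mu$ the induced map $L_\QQ\to\HH^2(F,\QQ)$. The class $\mu(h)$ is ample on $F$.

\begin{proposition}\label{compact}
The closure of $P$ in $\Mb$ is the closure of the six-dimensional part of the fixed locus of $\iota$ in $\Mb_{\rm reg}$. The components of $F$ are projective varieties with symplectic singularities, and $F\setminus P$ has codimension at least two.
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{count}. For the others we use a theorem of Kaledin \cite[Theorems 2.3 and 2.5]{Ka}: in a variety with symplectic singularities, the normalization of any irreducible Poisson subvariety has symplectic singularities, and in particular even dimension. We apply it to $\Mb/\iota$. The closures of the components of $P$ map finitely and birationally onto components of $\Sing(\Mb/\iota)$, which are Poisson. This proves the second claim.

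The image of $\Sing\Mb$ in $\Mb/\iota$ is Poisson too, so it meets these components in dimension at most four. The rest of $F\setminus P$ has dimension at most four by Lemma \ref{count}.
\end{proof}

\section{Deformations}\label{sec:def}

In this section we let $(S,h)$ vary. We connect any two pairs through projective families, and show that $F(S,h)$ deforms in a locally trivial way along them.

\subsection{Periods}

Fix an orientation of the positive three-spaces in $L_\RR$. Let $\cT$ be the set of pairs $(\sigma,h)\in\PP(L_\CC)\times L_\QQ$ such that
\[
\sigma^2=0,\qquad\sigma\cdot\bar\sigma>0,\qquad\sigma\cdot h=0,\qquad h^2>0,
\]
the triple $(\operatorname{Re}\sigma,\operatorname{Im}\sigma,h)$ is positively oriented, and $h$ is generic with respect to the lattice $L\cap\sigma^\perp$.

No vector $\delta\in\Lambda$ of square $-2$ is orthogonal to such a pair. Otherwise $\sum_{\gamma\in\Gamma}\gamma\delta$ would vanish by genericity, and $\delta$ would lie in $L^\perp$. By the surjectivity of the period map and the Torelli theorem, $(\sigma,h)$ comes from a marked $\Gamma$-surface on which $h$ is ample. Conversely, every pair $(S,h)$ as in Theorem \ref{main} arises in this way, since the orientation can be corrected by changing the sign of the marking.

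We consider two kinds of moves in $\cT$:
\begin{enumerate}
\item[(a)] fix $h$ and change $\sigma$;
\item[(b)] fix $\sigma$ and move $h$ along a segment of generic classes.
\end{enumerate}
In (a), the period ranges over a connected manifold, namely the complement of a locally finite union of divisors in a five-dimensional bounded symmetric domain.

\begin{lemma}\label{chain}
Any two elements of $\cT$ are related by a finite sequence of moves.
\end{lemma}

\begin{proof}
Let $h_1,h_2$ be their polarizations. We may suppose that they are integral and, by inserting a third element, that they are not proportional. Their common orthogonal contains vectors of both signs, so there is a real isotropic vector $f$ with $f\cdot h_1>0$ and $f\cdot h_2>0$. By density we can take $f\in L$. Choose $g\in L\cap f^\perp$ with $g^2>0$, and set $k=g+nf$ with $n\gg0$. Then $k^2=g^2$.

Let $h$ be $h_1$ or $h_2$. The number $m=h\cdot k$ tends to infinity with $n$, so $\ZZ h+\ZZ k$ is hyperbolic. Its index in its saturation is the content of $h\wedge g+n\,h\wedge f$. This is bounded, because $h\wedge g$ and $h\wedge f$ are independent.

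Let $\xi\ne0$ be a vector of $\ZZ h+\ZZ k$ orthogonal to a point of the segment $[h,k]$. Up to sign, $\xi=ah-bk$ with $a,b\ge1$. As $m^2>h^2k^2$, we must have $\xi\cdot h\le0\le\xi\cdot k$. Thus
\[
-\xi^2=a|\xi\cdot h|+b|\xi\cdot k|\ge|\xi\cdot h|+|\xi\cdot k|=a(m-h^2)+b(m-k^2),
\]
which tends to infinity with $n$. So if $n$ is large and $\sigma$ is a very general period orthogonal to $h$ and $k$, the segment $[h,k]$ consists of generic classes. Hence we can pass from both $h_1$ and $h_2$ to $k$.
\end{proof}

\subsection{Local triviality}

\begin{proposition}\label{trivial}
A move of type (b) changes neither $F$ nor $\mu$. Along a move of type (a), the varieties $F$ fit, locally on the base, into locally trivial projective families in which $\mu$ is flat.
\end{proposition}

\begin{proof}
In case (b), a wall for $v$ which meets the segment contains it, so we can keep the same $M$. The contraction $\rho$ is unchanged by Lemma \ref{curves}, and so is $\iota$, which is given by duality on a dense open set. By Proposition \ref{compact}, the pair $(\Mb,\iota)$ determines $F$.

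In case (a), take an algebraic family of $\Gamma$-surfaces polarized by $h$, with \'etale period map, and a small neighbourhood $\Delta$ of a point $0$ of its base. Since walls are locally finite, the polarization chosen on $Y_0$ remains suitable over $\Delta$. We get a smooth projective relative moduli space $\cM\to\Delta$, and $\mu(h)$ defines a contraction $\cM\to\overline\cM$ with fibers $M_t\to\Mb_t$.

By Lemma \ref{curves}, the classes of the curves contracted in $M_0$ lie in $\mu(L)^\perp$, so they remain Hodge classes over $\Delta$. Bakker and Lehn proved that, under this condition, a deformation of a hyperk\"ahler resolution induces a locally trivial deformation of the contracted variety \cite[Section 4]{BL}. So $\overline\cM\to\Delta$ is locally trivial. The duality acts on the complement of a subset of codimension at least two in $\cM$ and preserves $\mu(h)$. Hence it acts regularly on $\overline\cM$.

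Vector fields on $\Delta$ lift locally to $\overline\cM$, and after averaging the lifts are $\iota$-invariant. Their flows give $\iota$-equivariant local trivializations. By the first claim of Proposition \ref{compact}, these also trivialize the closures of the $P(S_t,h)$, and hence their normalizations. The classes $\mu(x)$ are flat on $\cM$, so they are flat on this family too.
\end{proof}

\begin{proposition}\label{fujiki}
For each component $F'$ of $F$ there is a constant $C>0$ such that $\int_{F'}\mu(x)^6=C\,(x^2)^3$ for all $x\in L_\QQ$. In particular $\mu:L_\QQ\to\HH^2(F',\QQ)$ is injective.
\end{proposition}

\begin{proof}
By Proposition \ref{trivial}, the polynomial $x\mapsto\int_{F'}\mu(x)^6$ is constant when we follow $F'$ along moves. For reasons of type, it is invariant under the rotations of the plane spanned by $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. As $\sigma$ varies in an open set, these rotations generate the Lie algebra $\mathfrak{so}(h^\perp)$. After a move of type (a), we may suppose that $\NS(S)^\Gamma$ has rank at least two. A move of type (b) then gives invariance under $\mathfrak{so}(h'^\perp)$ for some $h'$ not proportional to $h$. These two algebras generate $\mathfrak{so}(L_\RR)$, so the polynomial is a multiple of $(x^2)^3$. The constant is positive since $\mu(h)$ is ample.
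\end{proof}

\section{Kummer surfaces}\label{sec:kummer}

In this section we show that, for suitable Kummer surfaces, $F$ is the quotient of a manifold of OG6 type by a group of order sixteen.

A bundle on an abelian surface will be called \emph{symmetric} when it is endowed with a linearization for $\{\pm1\}$. Its stability is tested on invariant subsheaves, and it has sixteen traces. With the same notation as in \eqref{dimS}, the Lefschetz formula gives, for a stable symmetric bundle with $c_1=0$,
\begin{equation}\label{dimA}
e=2+rc-\frac s8,\qquad d^\pm=\frac{(r\pm2)c}{2}\mp r-\frac s{16}.
\end{equation}

\subsection{A reminder about O'Grady's sixfold}\label{reminder}

Let $J$ be a principally polarized abelian surface of Picard number one, with dual $\Jd$. Let $K$ be the moduli space of semistable sheaves of rank two on $J$ with trivial determinant and $c_2=2$, such that the cycle $c_2$ sums to zero in $J$. We need the following facts.
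\begin{itemize}
\item The variety $K$ is irreducible of dimension six, and its general point is a slope stable bundle. Its singular locus is a copy of $(J\times\Jd)/\pm1$, consisting of the sheaves $(I_x\otimes\ell)\oplus(I_{-x}\otimes\ell^{-1})$. The blow-up $\Kt$ of this locus is hyperk\"ahler, and defines the OG6 type \cite{OG03,LS}.
\item We have $\HH^2(\Kt,\ZZ)\simeq\HH^2(J,\ZZ)\oplus\langle-2\rangle^2$. The first summand is embedded by Donaldson's map. The second is spanned over $\QQ$ by the exceptional divisor and the divisor of non-locally free sheaves \cite{Ra}.
\item The automorphisms of $\Kt$ acting trivially on $\HH^2$ form the group $J[2]\times\Jd[2]$, which acts by translation and tensor product. The fixed loci of its non-trivial elements have dimension at most two \cite{MW}.
\end{itemize}
We denote by $K^\circ\subset K$ the dense open set of slope stable bundles with trivial stabilizer in $J[2]\times\Jd[2]$.

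\begin{lemma}\label{lift}
For $G\in K^\circ$, the involution $-1$ of $J$ lifts to an automorphism $\varphi$ of the total space of $G$ with $\det\varphi=1$ and $\varphi^2=-1$.
\end{lemma}

\begin{proof}
The involution $(-1)^*$ acts trivially on $\HH^2(\Kt)$, so it belongs to $J[2]\times\Jd[2]$. It is the identity on $\Sing K$, where this group acts faithfully. Hence it is the identity, and $(-1)^*G\simeq G$. Normalize a lift $\varphi$ by $\det\varphi=1$, so that $\varphi^2=\pm1$. If $\varphi^2=1$, then $G$ is a symmetric symplectic bundle with all traces equal to $\pm2$. Then \eqref{dimA} gives $d^+(G)=-2$, which is absurd.
\end{proof}

\subsection{Reduction to an abelian surface}

Choose a non-zero point $\tau\in J[2]$. Let $\pi:J\to B=J/\tau$ be the quotient, let $A$ be the dual of $B$, and let $\eta\in A[2]$ generate the kernel of $\pi^*:A\to\Jd$. The norm map $\Nm:\Jd\to A$ satisfies $\pi^*\circ\Nm=2$. So its kernel $\Gamma$ is a subgroup of order eight of $\Jd[2]$, and $\Nm(\Jd[2])=\{0,\eta\}$. In fact $\Gamma$ is the orthogonal of $\tau$ for the Weil pairing, so every subgroup of order eight occurs.

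We take $S=\Km(\Jd)$, with $\Gamma$ acting by translations. Then $Y=\Km(A)$, and the $C_i$ are the exceptional curves over $A[2]\setminus\{0,\eta\}$. The lattice $\NS(S)^\Gamma$ has rank three. Let $h_0$ be the nef and big class on $S$ induced by the polarization of $\Jd$. We choose an invariant ample class $h$ such that the half-open segment $(h_0,h]$ consists of generic classes.

The sheaves in $M$ are slope semistable for $h_0$. So the McKay functor $\Phi_A$ of $(A,\pm1)$ maps them to the category $\cA_A$ defined as in Section \ref{ambient}. As before, the S-equivalence class in $\cA_A$ is constant along a curve of $M$ exactly when this curve has degree zero for $\mu(h_0)$. By \eqref{vector}, the class $\Phi_A(v)$ has
\begin{equation}\label{invA}
\text{rank }4,\quad c_1=0,\quad c_2=4,\quad\text{trace $4$ at $0$ and $\eta$,}\quad\text{trace $0$ elsewhere}.
\end{equation}
Let $P_A$ be the moduli space of self-dual stable symmetric bundles on $A$ with these invariants. The pull-back to $\Jd$ of such a bundle descends to an equivariant bundle on $S$, which is stable for $h_0$ and hence for $h$. This identifies $P_A$ with the open subset of $P$ where $\Phi_A(\cE)$ is simple in $\cA_A$.

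\begin{lemma}\label{dense}
The open set $P_A$ is dense in $P$.
\end{lemma}

\begin{proof}
Let $Z$ be the closure in $M$ of a component of $P$. By Proposition \ref{fujiki}, $\int_Z\mu(h_0)^6>0$. So the S-equivalence classes of the objects $\Phi_A(\cE)$, for $\cE$ in this component, depend on six parameters. By Lemma \ref{countA} in the appendix, those with $\cE\in P\setminus P_A$ depend on at most five.
\end{proof}

\subsection{The Fourier--Mukai transform}

Linearize the Poincar\'e bundle $\cP$ on $A\times B$ so that $-1$ acts trivially at the origin. At a point $(a,b)\in A[2]\times B[2]$ it then acts by the Weil pairing $w(a,b)=\pm1$. Let $B_0=\pi(J[2])$, which is the kernel of $w(\eta,\cdot)$, and let $B_1=B[2]\setminus B_0$. Let $Q$ be the moduli space of self-dual stable symmetric bundles on $B$ with
\begin{equation}\label{invB}
\text{rank }4,\quad c_1=0,\quad c_2=4,\quad\text{trace $0$ on $B_0$,}\quad\text{trace $-2$ on $B_1$}.
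\end{equation}

\begin{proposition}\label{FM}
The spaces $P_A$ and $Q$ are isomorphic.
\end{proposition}

\begin{proof}
Fix $b_1\in B_1$, and let $\Psi(E)$ be the Fourier--Mukai transform of $E\otimes\cP_{b_1}$, shifted by $[1]$. This is an equivalence \cite{Mu}, and it lifts to symmetric objects.

We claim that $\Psi(\cA_A)=\cA_B$. This can be checked after forgetting linearizations. The line bundles of degree zero are simple in $\cA_A$, and $\Psi$ maps them to the objects $\cO_b[-1]$. So all skyscraper sheaves are stable of phase one for the stability condition transported by $\Psi$. By \cite[Sections 10 and 15]{Br}, its semistable objects of phase one are then generated by the skyscrapers and by the shifts of the slope semistable sheaves of some fixed slope. There is only one notion of slope, since $B$ has Picard number one. The fixed slope is zero because $\Psi(\cO_0[-1])=\cO_B$. This proves the claim.

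Thus $\Psi$ preserves simple objects, and the simple objects of positive rank are the stable bundles. By Grothendieck duality \cite[(3.8)]{Mu}, and because the canonical bundle is equivariantly trivial, $\Psi$ commutes with duality up to $(-1)^*$. The latter is the identity on symmetric objects.

Finally, $\Psi$ preserves the Chern character $(4,0,-4)$. For $E$ as in \eqref{invA}, the Lefschetz formula shows that the trace of $\Psi(E)$ at $b\in B[2]$ is
\[
-\tfrac14\big(4+4\,w(\eta,b+b_1)\big)=w(\eta,b)-1.
\]
So \eqref{invA} corresponds to \eqref{invB}.
\end{proof}

\subsection{Norms of rank two bundles}

Let $G$ be a rank two bundle on $J$ with trivial determinant. The exchange of the factors is a descent datum on $G\otimes\tau^*G$, and defines an orthogonal bundle $\NN(G)$ of rank four on $B$. We have
\[
\NN(\tau^*G)\simeq\NN(G),\qquad\NN(G\otimes\ell)\simeq\NN(G)\otimes\Nm(\ell),\qquad c_2(\NN(G))=2c_2(G),
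\]
and also
\begin{equation}\label{wedge}
\wedge^2\pi^*\NN(G)\simeq\ad G\oplus\tau^*\ad G.
\end{equation}
Consider the subgroup $H=\langle\tau\rangle\times\Gamma\simeq(\ZZ/2)^4$ of $J[2]\times\Jd[2]$.

\begin{proposition}\label{norm}
The norm defines a morphism $K^\circ\to Q$ with dense image, whose non-empty fibers are the $H$-orbits.
\end{proposition}

\begin{proof}
\emph{Step 1: the morphism.} Let $G\in K^\circ$. Recall that tensor products of slope stable bundles are polystable. A line bundle summand $\ell$ of $\ad G$ would give an isomorphism $G\otimes\ell\simeq G$. Then $\ell$ would lie in $\Jd[2]$, hence be trivial, which contradicts the simplicity of $G$. So $\ad G$ is slope stable. Its orthogonal form is therefore unique up to scalar. It follows that for $G'\in K^\circ$,
\begin{equation}\label{adjoint}
\ad G'\simeq\ad G\quad\Longleftrightarrow\quad G'\simeq G\otimes\ell\ \text{ for some }\ell\in\Jd[2].
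\end{equation}
In particular $\ad G\not\simeq\tau^*\ad G$. The endomorphism bundle of $G\otimes\tau^*G$ is $(\cO\oplus\ad G)\otimes(\cO\oplus\tau^*\ad G)$, so $G\otimes\tau^*G$ is simple. Being polystable, it is slope stable, and so is $\NN(G)$.

With $\varphi$ as in Lemma \ref{lift}, the map $\varphi\otimes\tau^*\varphi$ makes $\NN(G)$ symmetric and preserves its orthogonal form. At the points of $J[2]$ the eigenvalues of $\varphi$ are $i$ and $-i$, so the traces on $B_0$ vanish. A point of $B_1$ is the image of a point $x$ with $x+\tau=-x$. The involution of the fiber $G_x\otimes G_{-x}$ is $u\otimes u'\mapsto\varphi(u')\otimes\varphi(u)$, and its trace is $\operatorname{tr}(\varphi^2)=-2$. Hence $\NN(G)\in Q$.

\emph{Step 2: the fibers.} The bundle $\NN(G)$ has two linearizations, and only one of them satisfies \eqref{invB}. So we only have to compare underlying bundles, and the morphism is $H$-invariant. Conversely, suppose that $\NN(G')\simeq\NN(G)$. By \eqref{wedge} and \eqref{adjoint}, $G'$ is isomorphic to $G\otimes\ell$ or to $\tau^*G\otimes\ell$, for some $\ell\in\Jd[2]$. If $\Nm(\ell)=\eta$, then $\NN(G)\simeq\NN(G)\otimes\eta$, contradicting the simplicity of $\pi^*\NN(G)$. So $\ell\in\Gamma$.

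\emph{Step 3: every point of $Q$ is a twisted norm.} Let $V\in Q$. At the points of $B_1$ the involution has eigenspaces of odd dimension, so the invariant form on $V$ is orthogonal. The line bundle $\det V$ has order at most two, and $-1$ acts on its fibers by $w(\eta,\cdot)$. Hence $\det V=\eta$. So $\pi^*V$ has an orientation, which is preserved by $-1$ and reversed by $\tau$, and
\[
\wedge^2\pi^*V=W\oplus\tau^*W,
\]
where $W=\wedge^2_+\pi^*V$ is a symmetric $SO_3$-bundle. At each point of $J[2]$, the involution has eigenvalues $(1,1,-1,-1)$ on $\pi^*V$, and thus $(1,-1,-1)$ on $W$.

We claim that $w_2(W)=0$. It suffices to check this on the real two-dimensional subtori of $J$, which generate $\HH_2(J,\ZZ/2)$. Reduce the structure group equivariantly to the compact group $SO(3)$. On such a subtorus, the resulting real bundle has an invariant unit section: choose it on the fixed axes at the four fixed points, and extend it using the simple connectedness of the $2$-sphere. The orthogonal of this section is a symmetric complex line bundle, on which the involution acts by $-1$ at all four fixed points. After a change of sign it descends to the quotient sphere, so its degree is even. This proves the claim.

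Therefore $W\simeq\ad G$, for some rank two bundle $G$ with trivial determinant. Since $PO_4=(PGL_2\times PGL_2)\rtimes\ZZ/2$, a $PO_4$-bundle is the same as an \'etale double cover endowed with a $PGL_2$-bundle. Thus $V$ and $\NN(G)$ define the same $PO_4$-bundle, and
\[
V\simeq\NN(G)\otimes\zeta\qquad\text{for some }\zeta\in A[2].
\]
In particular $c_2(G)=2$. Moreover $G$ is slope stable. Indeed, a line bundle $\ell\subset G$ of non-negative degree would give a line bundle $\Nm(\ell)\otimes\zeta\subset V$ of non-negative degree. Together with its image under $-1$, it would generate a destabilizing invariant subsheaf.

\emph{Step 4: density.} Write $G=t_x^*G_0$, where $t_x$ is a translation and $G_0\in K$. Since $W$ is symmetric, $(-1)^*G\simeq G\otimes\ell$ for some $\ell\in\Jd[2]$. We saw in the proof of Lemma \ref{lift} that $(-1)^*G_0\simeq G_0$, so $G_0\simeq t_{2x}^*G_0\otimes\ell$. Comparing the sums of the cycles $c_2$ gives $4x=0$.

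There are thus finitely many possibilities for $x$ and $\zeta$, and the $V$ for which $G_0\notin K^\circ$ form a set of dimension less than six. But $Q\simeq P_A$ has pure dimension six. So for $V$ general in any component of $Q$ we have $G_0\in K^\circ$. Then $2x=0$, and $G\in K^\circ$.

Now $V$ is simple, so its linearization is the product of that of $\NN(G)$ with one of $\zeta$. The latter acts by $\pm w(\zeta,\cdot)$, and this function is constant on $B_1$ by \eqref{invB}. Hence $\zeta\in\{0,\eta\}$. So $\zeta=\Nm(\ell')$ for some $\ell'\in\Jd[2]$, and $V\simeq\NN(G\otimes\ell')$.
\end{proof}

\subsection{The smooth cover}

\begin{proposition}\label{special}
For the pair $(S,h)$ above, $F\simeq X/H$, where $X$ is a projective hyperk\"ahler manifold birational to $\Kt$, on which $H$ acts faithfully and symplectically.
\end{proposition}

\begin{proof}
By Lemma \ref{dense} and Propositions \ref{FM} and \ref{norm}, $F$ is irreducible and birational to $\Kt/H$. Both varieties have canonical singularities and trivial canonical class. The second is terminal, since the fixed loci have codimension at least four. So every prime divisor of $F$ appears as a divisor on $\Kt/H$.

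It follows that $\Cl(F)_\QQ$ is the quotient of $\Cl(\Kt/H)_\QQ=\NS(\Kt)_\QQ\simeq\QQ^3$ by the classes of the divisors contracted in $F$. By Proposition \ref{fujiki}, $\mu(\NS(S)^\Gamma)$ provides three independent $\QQ$-Cartier classes on $F$. Hence no divisor is contracted, and $F$ is $\QQ$-factorial and terminal.

Let $X$ be the normalization of $F$ in the function field of $\Kt$. It is isomorphic to $\Kt$ in codimension one, and \'etale over $F$ in codimension one. So it is terminal with trivial canonical class. It is $\QQ$-factorial, because $H$ acts trivially on $\Cl(X)_\QQ$. A projective $\QQ$-factorial terminal minimal model of a hyperk\"ahler manifold is itself a hyperk\"ahler manifold (\cite{Na}; see \cite[Section 6]{GLR}). This concludes the proof.
\end{proof}

Birational projective hyperk\"ahler manifolds are deformation equivalent \cite{Hu99}, so $X$ is of OG6 type.

\section{Locally complete families}\label{sec:families}

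In this section we prove the three parts of Theorem \ref{main} in turn, and then describe the family of smallest degree.

\subsection{Construction of the sixfolds}

Consider a locally trivial family $F_t$ over a small ball, as in Proposition \ref{trivial}. Suppose that one fiber is the quotient of a manifold of OG6 type by a faithful symplectic action of $H$. The quotient map is \'etale over the smooth locus. The smooth loci of the $F_t$ form a topologically trivial fibration, as one sees by gluing lifts of vector fields with a partition of unity. So the cover extends to all of them. The normalization of the total space in this cover is again locally trivial, hence is a smooth projective family. Thus every fiber is a quotient of the same kind.

By Lemma \ref{chain} and Proposition \ref{special}, we conclude that
\[
F(S,h)=X(S,h)/H
\]
for all pairs $(S,h)$, with $X(S,h)$ of OG6 type. By Proposition \ref{compact}, the preimage of $P(S,h)$ has a complement of codimension at least two, so it is simply connected. It is \'etale over $P(S,h)$ by purity. This proves the first part of Theorem \ref{main}.

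\subsection{The second cohomology}

Write $X=X(S,h)$, and pull $\mu$ back to $X$. Since $b_2(X)=8$, Proposition \ref{fujiki} shows that $\mu:L_\QQ\to\HH^2(X,\QQ)$ is an isomorphism of Hodge structures. By the Fujiki relation, $q(\mu(x))$ is a positive multiple of $x^2$. The class $\mu(h)$ is ample. By Lemma \ref{chain} and Proposition \ref{trivial}, the maps $\mu$ attached to any two elements of $\cT$ differ by a parallel transport operator. In particular the form $q\circ\mu$ and the lattice
\[
L'=\mu^{-1}\big(\HH^2(X,\ZZ)\big)\subset L_\QQ
\]
are the same for all elements of $\cT$. The second part of Theorem \ref{main} is the following statement.

\begin{proposition}\label{lattice}
After multiplying $\mu$ by a positive rational constant, we have $q(\mu(x))=x^2/2$ and $L'=L$.
\end{proposition}

\begin{proof}
Take $S=\Km(\Jd)$ as in Section \ref{sec:kummer}. Its sixteen exceptional curves form two $\Gamma$-orbits, indexed by affine hyperplanes of $\Jd[2]$. So the half-sums $\varepsilon_1,\varepsilon_2$ of these orbits are integral classes, of square $-4$. Comparing discriminants, we get
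\[
L=\HH^2(\Jd,\ZZ)(2)\oplus\ZZ\varepsilon_1\oplus\ZZ\varepsilon_2 .
\]

Suppose that $J$ is very general. By Section \ref{reminder}, the transcendental lattice of $X$ is Hodge isometric to the transcendental lattice $T$ of $J\simeq\Jd$. The only Hodge endomorphisms of $T_\QQ$ are the scalars. So we can rescale $\mu$ in such a way that $q(\mu(x))=x^2/2$ and $T\subset L'$. The first condition shows that the scaling factor does not depend on $J$.

Now vary the complex structure on the real torus underlying $\Jd$, keeping $\Gamma$ and the marking. Then $T$ runs over the orthogonals of all vectors of square two in $\HH^2(\Jd,\ZZ)$. These generate $\HH^2(\Jd,\ZZ)$, which is therefore contained in $L'$. It is unimodular for $q$, so it splits off. Its complement $L''\subset\QQ\varepsilon_1\oplus\QQ\varepsilon_2$ is even and negative definite, of rank two and discriminant four. Hence $L''$ has an orthogonal basis $e_1,e_2$ with $q(e_i)=-2$.

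The product of the reflections in the eight curves of the first orbit commutes with $\Gamma$ and preserves the orientation. It acts on $\cT$ by a change of marking, so it preserves $L'$. On $L$ it is the reflection in $\varepsilon_1$. But the only reflections of $L''$ are those in $e_1$, $e_2$ and $e_1\pm e_2$. As $q(\varepsilon_1)=-2$ and $q(e_1\pm e_2)=-4$, the rational vector $\varepsilon_1$ must be $\pm e_1$ or $\pm e_2$. Then $\varepsilon_2$ is the other one, up to sign, and $L'=L$.
\end{proof}

\subsection{All projective sixfolds of OG6 type}

Let $X'$ be a projective manifold of OG6 type. Choose a parallel transport operator from $X'$ to one of our sixfolds, and compose it with $\mu^{-1}$. This identifies $\HH^2(X',\ZZ)(2)$ with $L$. Let $\sigma$ be the period of $X'$, and let $h$ be an ample class on $X'$ which is generic. Parallel transport preserves the natural orientation of positive three-spaces \cite[Section 4]{Ma}, so $(\sigma,h)\in\cT$.

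Let $(S,h)$ be the corresponding $\Gamma$-surface. The resulting map
\[
\HH^2(X',\ZZ)\longrightarrow\HH^2(X(S,h),\ZZ)
\]
is a parallel transport operator and a Hodge isometry, and it sends an ample class to an ample class. By the Torelli theorem of Verbitsky and Markman \cite[Theorem 1.3]{Ma}, it is induced by an isomorphism. This completes the proof of Theorem \ref{main}.\qed

\begin{corollary}
When $(S,h)$ varies among polarized $\Gamma$-surfaces, the polarized sixfolds $X(S,h)$ form locally complete five-dimensional families. The general member of every component of every moduli space of polarized manifolds of OG6 type is obtained in this way.
\end{corollary}

\begin{proof}
By Proposition \ref{lattice}, the polarized period maps of $S$ and $X(S,h)$ coincide, and the first one is a local isomorphism. The previous argument applies to a given polarization of $X'$ as soon as it is generic. This excludes finitely many Noether--Lefschetz divisors in each moduli space.
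\end{proof}

\subsection{An explicit example}

Let $\Gamma$ act on $\PP^3$ through the three transformations which send $(x_0,x_1,x_2,x_3)$ to
\[
(x_0,x_1,-x_2,-x_3),\qquad(x_0,-x_1,x_2,-x_3),\qquad(x_1,x_0,x_3,x_2).
\]
The invariant quartic forms are
\begin{multline}\label{quartic}
a_1(x_0^4+x_1^4)+a_2(x_2^4+x_3^4)+a_3x_0^2x_1^2+a_4x_2^2x_3^2\\
+a_5(x_0^2x_2^2+x_1^2x_3^2)+a_6(x_0^2x_3^2+x_1^2x_2^2)+a_7x_0x_1x_2x_3 .
\end{multline}

\begin{corollary}
The general manifold of OG6 type with a polarization of square two is $X(S,h)$, where $S$ is a quartic surface of the form \eqref{quartic} and $h$ is the hyperplane class.
\end{corollary}

\begin{proof}
The family contains the Fermat quartic, so its general member is smooth. The action is symplectic, since the three generators have determinant one and fix the equation. The Kodaira--Spencer map from quartic forms to first order deformations of $(S,h)$ is surjective and equivariant, so it remains surjective on invariants. Hence the period map of the family is a submersion, and $h$ is generic for its general member. We have $q(\mu(h))=h^2/2=2$.

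It remains to see that the moduli space is irreducible. A vector of square two in $\HH^2(J,\ZZ)\oplus\langle-2\rangle^2$ has divisibility one. By Eichler's criterion, these vectors form a single orbit under the group of orientation preserving isometries, which is the monodromy group by \cite{MR}.
\end{proof}

\medskip\noindent{\sc Problem}. Find equations for these sixfolds in terms of $a_1,\dots,a_7$, for instance by realizing them as orbital degeneracy loci in the sense of \cite{BFMT}.

\appendix
\section{Parameter counts}\label{app}

This appendix bounds the dimensions of the loci of strictly semistable objects. An S-equivalence class in $\cA$ or $\cA_A$ is represented by a direct sum
\[
\bigoplus_jE_j\oplus T[-1],
\]
where the $E_j$ are stable equivariant bundles of slope zero whose ranks add up to four, and $T$ is a semisimple equivariant sheaf of finite length. Each free orbit in $T$ contributes two parameters, and the other orbits contribute none. We write $c_j=c_2(E_j)$.

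\begin{proof}[Proof of Lemma \ref{count}]
We have $\sum\ch_2(E_j)\ge-16$. Bogomolov's inequality and the Hodge index theorem then give $c_1(E_j)^2\ge-128$. As $h$ is generic, $c_1(E_j)=0$. Hence $c_j\ge0$ and
\[
\sum_jc_j+\operatorname{length}T=16.
\]
The length of $T$ is a multiple of four, and $T$ depends on at most $4-\sum c_j/4$ parameters. If there is a factor of rank four, then $T\ne0$, so this factor has $c\le12$.

Formula \eqref{dimS} gives the bounds of Table \ref{bounds}. Here we use that $s\ge14$ in odd rank, and that $s=56$ for a symplectic bundle of rank two. For an orthogonal bundle of rank two, $d^-$ is even and at most $3/2$, so it vanishes.

\begin{table}[ht]
\centering
\caption{Upper bounds for a stable factor with $c_2=c\le16$}\label{bounds}
\medskip
\begin{tabular}{ccc}\toprule
rank & $e-c/4$ & $d^\pm-c/4$, if self-dual\\ \midrule
$1$ & $0$ & $0$\\
$2$ & $1+c/4$ & $0$\\
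$3$ & $c/2-2$ & $1$\\
$4$ & $3c/4-2$ & not needed\\ \bottomrule
\end{tabular}
\end{table}

The total number of parameters is at most $4+\sum(e(E_j)-c_j/4)$, where the sum is over the distinct factors. This is at most $11$ if there is a factor of rank four, and at most $10$ otherwise. This proves the first claim.

In a self-dual class, the $E_j$ are self-dual or come in dual pairs. There are three cases.
\begin{itemize}
\item There is a factor of rank four. If $T$ contains a free orbit, the corresponding sheaf $\cE\in M$ is slope stable for $h$ and not locally free at some point outside the $C_i$. Varying the quotient $\cE^{**}\to\cE^{**}/\cE$ at this point gives a complete curve through $\cE$ contracted by $\rho$. So $\rho(\cE)\notin\Mb_{\rm reg}$. If $T$ contains no free orbit, the number of parameters is $d^+\le3$ or $d^-\le5$.
\item There is a dual pair of rank two, each member having $c_2=c$. The number of parameters is at most $(1+c/2)+(4-c/2)=5$.
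\item Otherwise, each factor has rank one, or is self-dual of rank two or three. Table \ref{bounds} gives at most $5$ parameters.
\end{itemize}
In each case the number of parameters is a sum of even integers, so it is at most four.
\end{proof}

\begin{lemma}\label{countA}
In the situation of Section \ref{sec:kummer}, the S-equivalence classes of the objects $\Phi_A(\cE)$, for $\cE\in P\setminus P_A$, depend on at most five parameters.
\end{lemma}

\begin{proof}
Since $A$ has Picard number one, $c_1(E_j)=0$. So $c_j\ge0$ and $\sum c_j+\operatorname{length}T=4$. The sheaf $T$ depends on at most $4-\sum c_j$ parameters, with equality only if it consists of free orbits.

The object $\Phi_A(\cE)$ is a symplectic bundle on $A\setminus\{0,\eta\}$. Let $I$ be a maximal invariant isotropic subsheaf of slope zero. Then $I^\perp/I$ is, in codimension one, an orthogonal sum of stable symplectic bundles. So the $E_j$ can be grouped into symplectic bundles and pairs $(E_j,E_j^*)$, where possibly $E_j\simeq E_j^*$. We now apply \eqref{dimA}.
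\begin{itemize}
\item There is a factor of rank four. Then $c\le3$ and $d^+\le3c-4$. If $c=3$, then $T$ is supported at a fixed point, and there are at most $5$ parameters. If $c\le2$, there are at most $(3c-4)+(4-c)\le4$.
\item There is a pair of rank two. There are at most $(2+2c-s/8)+(4-2c)\le6$ parameters. Equality would force $s=0$ and $T$ to consist of free orbits. All the traces of $\Phi_A(\cE)$ would then vanish, contradicting \eqref{invA}.
\item Otherwise, each factor has rank one and is rigid, or is symplectic of rank two with $d^+=2c-6\le c$. There are at most $4$ parameters.\qedhere
\end{itemize}
\end{proof}

\end{document}
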